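\documentclass[11pt, a4paper, fleqn]{article}
\usepackage{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{applemma}{Lemma}[section]
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{introremark}[introtheorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bb}[1]{\mathbf{#1}}
\newcommand{\sh}[1]{\mathcal{#1}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\proet}{\mathrm{pro\acute{e}t}}
\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\Per}{\mathsf{Per}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
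\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Lie}{Lie}

\title{\textsc{On the anabelian Hom-conjecture in higher dimensions over $p$-adic fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a form of Grothendieck's anabelian Hom-conjecture over $p$-adic fields, for targets of any dimension. Let $Y$ be a smooth subvariety of an abelian variety which no non-zero translation preserves. Then every dominant map of \'etale homotopy types from a smooth projective variety to $Y$ determines a unique surjective morphism with the same effect on $1$-forms. The proof rests on a stationary phase formula for the rank one $p$-adic Simpson correspondence.
\end{abstract}

\section*{Introduction}

The unipotent $p$-adic Simpson correspondence \cite{SN} describes unipotent Higgs bundles on a smooth proper variety, together with their cohomology, in terms of its \'etale homotopy type. This suggests asking how much algebraic geometry can be extracted from the homotopy type in the same way. In this paper we extract morphisms of varieties. Doing so is the higher-dimensional form of Grothendieck's anabelian Hom-conjecture, in the framework of Schmidt and Stix \cite{SS}.

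Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic $p$. Let $X$ and $Y$ be smooth, projective, geometrically connected varieties over $K$. A \emph{homotopy map} $f \colon X_\et \to Y_\et$ is a pointed map of \'etale homotopy types over $(\Spec K)_\et$. We call $f$ \emph{dominant} if it is non-zero on $\HH^{2\dim Y}(Y_{\Kb},\bb{Q}_p)$; for a morphism of varieties this is equivalent to surjectivity. By the Hodge--Tate decomposition, $f$ induces a pullback $f^*$ on global differential forms. The \emph{stabilizer} of a subvariety of an abelian variety is the group of translations over $\Kb$ which preserve it.

\begin{introtheorem}[Thm.~\ref{thm:main}]\label{intro:main}
Let $f \colon X_\et \to Y_\et$ be a dominant homotopy map. Let $a \colon Y \to B$ be a morphism to a torsor under an abelian variety, and suppose that $\Yb = a(Y)$ has trivial stabilizer. Then there is a unique $K$-morphism $g \colon X \to \Yb$ such that
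\[
  g^*\omega = f^*a^*\omega \quad \text{for all } \omega \in \HH^0(B,\Omega^1_B),
\]
and $g$ is surjective.
\end{introtheorem}

Nothing further is assumed about $X$, there is no condition on the reduction of any of the varieties, and $\Yb$ may be singular. Every $Y$ has a canonical map $a$ of this kind, obtained by dividing its Albanese image by the stabilizer. The resulting $\Yb$ has positive dimension unless the Albanese map is surjective. When $a$ is an embedding we obtain the following.

\begin{introcorollary}[\S\ref{sec:finish}]\label{intro:cor}
Suppose that $Y$ is a closed subvariety of an abelian variety, with trivial stabilizer.
\begin{enumerate}
\item For each dominant homotopy map $f \colon X_\et \to Y_\et$ there is a unique surjective morphism $f^{\mathrm{alg}} \colon X \to Y$ which induces $f^*$ on $\HH^0(Y,\Omega^1_Y)$. This construction respects composition, and $(g_\et)^{\mathrm{alg}} = g$ for a surjective morphism $g$. In particular, $X$ dominates $Y$ if and only if $X_\et$ dominates $Y_\et$.
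\item If $T_p\Alb(Y)$ has no non-zero subrepresentation on which inertia acts through a finite quotient, then $f$ and $f^{\mathrm{alg}}$ induce the same map $T_p\Alb(X) \to T_p\Alb(Y)$.
\end{enumerate}
\end{introcorollary}

This applies, for example, to all smooth closed subvarieties of products of curves of genus at least $2$. It also applies to smooth theta divisors, whose geometric fundamental group is abelian as soon as their dimension is at least $2$. Note that no algebraic map from $X$ to an abelian variety is given at the start. Tate's isogeny theorem is false over $p$-adic fields, so the algebraicity of $f^*$ on $1$-forms is itself part of the conclusion.

\begin{introremark}
A condition on the stabilizer is necessary. Lifts of an ordinary elliptic curve with Serre--Tate parameters $q^u$, for a fixed non-torsion $q$ and $u \in \bb{Z}_p^\times$, have isomorphic Tate modules at all primes. They are therefore homotopy equivalent over $K$, but they fall into uncountably many isogeny classes.

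We leave two questions open. For a finite non-trivial stabilizer we only construct a morphism to the quotient. And, as in \cite[Thm.~1.2]{SS}, we obtain a retraction and not a bijection: we do not show that $f$ is homotopic to $f^{\mathrm{alg}}$.
\end{introremark}

\subsection*{Strategy of proof}

Let $C$ be the completion of $\Kb$ and let $T = T_pB$. A $1$-form $\omega$ on $B$ is the same as a Galois equivariant map $z \colon T \to C(1)$. We study the family of characters $e^{sz}$ of $T$, where $s$ runs through a disc on which Galois acts by the cyclotomic character. The Higgs field of $e^{sz}$ is $s\omega$. Hence, for $s \neq 0$, its cohomology on a variety is a direct sum of contributions from the connected components $Z$ of the zero locus of $\omega$.

We determine the Galois action on these contributions (Theorem~\ref{thm:phase}). The one from $Z$ is generically a successive extension of the rank one module generated by $e^{-sc}$, where $c \in C(1)$ is the Fontaine integral of $\omega$ up to a point of $Z$. We call $c$ a critical value. Modulo a power of $s$ the local systems are unipotent, which is the range of \cite{SN}, and there $c$ is invisible because $e^{-sc}$ is a unit in $C[[s]]$. Over a disc, $c$ is detected with a precision inversely proportional to the radius. The covers attached to $p^nT$ allow arbitrarily large discs.

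Consequently a dominant homotopy map forces the critical values of a general $\omega$ on the smooth locus of $\Yb$ to occur on $X$ (Theorem~\ref{thm:compare}). Varying $\omega$, we turn this into an algebraic correspondence between $X$ and $\Yb$ on which the $1$-forms match (Proposition~\ref{prop:differentiate}). The Gauss map then produces $g$ (Proposition~\ref{prop:morphism}).

\subsection*{Relation with other works}

For a hyperbolic curve $Y$ over a sub-$p$-adic field, the Hom-conjecture is Mochizuki's theorem \cite{Mo}, and the idea of recovering $1$-forms from the Hodge--Tate decomposition is his. Schmidt and Stix \cite{SS} treat isomorphisms between subvarieties of products of hyperbolic curves over finitely generated fields. They use reduction to finite fields, and they remark that they could not extend this to sub-$p$-adic fields. For iterated fibrations in hyperbolic curves see Carlson \cite{Ca}; for the much finer invariant given by the \'etale topos see Carlson and Stix \cite{CS}. Wang \cite{Wa} studies Hodge-theoretic analogues of the anabelian conjectures. Our proof does not use any anabelian theorem for curves.

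The local computation in \S\ref{sec:local} is the rank one case, in a family, of the one behind the $p$-adic Simpson correspondence \cite{Fa, He}. Localizing cohomology at the zeros of a $1$-form is familiar from generic vanishing \cite{GL}. Cohomology with coefficients in a completed group ring is the Mellin transform of \cite{GaL, BSS}, and the model for Theorem~\ref{thm:phase} is Laumon's stationary phase principle \cite{La}. The integrals are those of Fontaine \cite{Fo}; see also \cite{IMZ}. Proposition~\ref{prop:morphism} is in the spirit of Catanese's generalized Castelnuovo--de Franchis theorem \cite{Cat}. The lemma on Gauss maps in Appendix~\ref{app} is due to Weissauer \cite{We}.

\subsection*{Notations and conventions}

We write $G_K = \mathrm{Gal}(\Kb/K)$. To \emph{enlarge $K$} means to replace it by a finite extension. A fixed generator of $\bb{Z}_p(1)$ identifies $C(1)$ with $C$ as a normed space. By Tate \cite{Ta}, we have $C^{G_K} = K$, and $\HH^0(G_K,C(j)) = \HH^1(G_K,C(j)) = 0$ for $j \neq 0$.

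We pass freely between a variety and its adic space. We use the pro-\'etale site of \cite{Sch}, with its completed structure sheaf $\Oh$ and its projection $\nu$ to the \'etale site. For $X$ smooth and proper over $K$, the edge maps of the Hodge--Tate spectral sequence give an isomorphism of graded algebras (see \cite{Sch} or \cite[\S3]{SN})
\begin{equation}\label{eq:HT}
  \bigoplus_j \big(\HH^j(X_C,\bb{Q}_p) \otimes C(j)\big)^{G_K} \cong \bigoplus_j \HH^0(X,\Omega^j_X).
\end{equation}

\tableofcontents

\section{Periods and critical values}

Throughout \S\S1--2, $T$ is a finite free $\bb{Z}_p$-module with a continuous action of $G_K$. We regard it as a pro-\'etale sheaf on every space over $K$. In this section we attach $1$-forms to a $T$-torsor, and we integrate them.

\subsection{The Higgs field of a torsor}

\begin{definition}
A \emph{period} is a $\bb{Z}_p$-linear map $z \colon T \to C(1)$ which is equivariant for an open subgroup of $G_K$.
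\end{definition}

By Galois descent, the periods are the $\Kb$-points of the finite-dimensional $K$-vector space $\Per = \Hom_{G_K}(T,C(1))$, which we view as an affine space. When working with a single period, we enlarge $K$ so that it is $K$-rational. It then defines a map of sheaves $T \to \Oh(1)$.

\begin{theorem}[{\cite{Hy}, \cite[Cor.~6.19]{Sch}}]\label{thm:hyodo}
Let $X$ be a smooth rigid-analytic space over $K$. Then $\nu_*\Oh(1) = 0$, and there is a functorial $\sh{O}_X$-linear isomorphism $R^1\nu_*\Oh(1) \cong \Omega^1_X$.
\end{theorem}

We fix the sign so that the Kummer torsor of a unit $u$ corresponds to $d\log u$. The theorem says that $\Oh(1)$-torsors on $X$ have no non-trivial automorphisms and are classified by $1$-forms.

\begin{definition}
For a $T$-torsor $P$ on $X$ and a period $z$, we let $\omega_P(z) \in \HH^0(X,\Omega^1_X)$ be the class of the $\Oh(1)$-torsor $z_*P$.
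\end{definition}

This form is linear in $z$, additive in $P$ and compatible with pullback. For proper $X$, it corresponds under \eqref{eq:HT} to the image under $z$ of the class of $P$ in $\HH^1(X_C,T)$.

\begin{example}\label{ex:kummer}
Let $B$ be an abelian variety, $T = T_pB$ and $Q_B = \varprojlim_{[p]} B$. Since $\HH^1(B_C,\bb{Q}_p) = \Hom(T,\bb{Q}_p)$, the map $z \mapsto \omega_{Q_B}(z)$ is an isomorphism $\Per \cong \HH^0(B,\Omega^1_B)$.
\end{example}

\subsection{Fontaine integrals}

Fix a smooth $X$, a $T$-torsor $P$ on $X$ and a period $z$, and put $\omega = \omega_P(z)$. Let $x \in X(\Kb)$. By Tate's theorem there is a unique map $z_x \colon P_x \to C(1)$ which is equivariant for an open subgroup of $G_K$ and satisfies
\[
  z_x(\tilde{x}+t) = z_x(\tilde{x}) + z(t) \qquad (\tilde{x} \in P_x,\ t \in T).
\]

\begin{definition}
The \emph{value} of $(P,z)$ at $x$ is the compact set $v(x) = z_x(P_x) \subset C(1)$. It is a coset of $z(T)$.
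\end{definition}

A \emph{chart} is an affinoid $V$, \'etale over $X$, with a map $(u_1,\dots,u_d)$ to the torus $\{|u_i| = 1\}$ which is a composite of rational embeddings and finite \'etale maps. Charts which are open in $X$ form a basis of its topology \cite[Cor.~1.6.10, Lemma~2.2.8]{Hu}. Compatible systems $\tilde{u}$ of $p$-power roots of the $u_i$ form a torsor $\widetilde{V} \to V$ under $\Gamma = \bb{Z}_p(1)^d$, and $V_\infty = \widetilde{V}_C$ is affinoid perfectoid. On $V$ we write
\[
  \omega = \sum_i \omega_i \, d\log u_i, \qquad \langle \gamma,\omega\rangle = \sum_i \gamma_i\omega_i \in \sh{O}(V)(1) \quad \text{for } \gamma = (\gamma_i) \in \Gamma.
\]

\begin{lemma}\label{lem:F}
There is a unique section $F$ of $\Oh(1)$ on $P \times_X \widetilde{V}$ such that
\begin{equation}\label{eq:F}
  F(\tilde{x}+t,\tilde{u}+\gamma) = F(\tilde{x},\tilde{u}) + z(t) - \langle\gamma,\omega\rangle.
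\end{equation}
It is bounded. Moreover, let $(\tilde{x},\tilde{u})$ lie over $x \in V(\Kb)$.
\begin{enumerate}
\item If $\omega$ vanishes at $x$, then $z_x(\tilde{x}) = F(\tilde{x},\tilde{u})$.
\item If $d = 1$ and $u_1(x)$ is a $p$-power root of unity, so that $\tilde{u} \in \bb{Q}_p(1)$, then $z_x(\tilde{x}) = F(\tilde{x},\tilde{u}) + \omega_1(x)\tilde{u}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The torsor $z_*P$ and the pushout of $\widetilde{V}$ along $\langle -,\omega\rangle$ both have class $\omega$. By Theorem~\ref{thm:hyodo} there is a unique isomorphism between them. To give such an isomorphism is to give the difference $F$ of their tautological sections, subject to \eqref{eq:F}. The section $F$ is bounded by quasi-compactness.

In both formulas, the right hand side is independent of $\tilde{u}$ by \eqref{eq:F}. It is equivariant for an open subgroup because $F$ is defined over $K$. It therefore has the properties which characterize $z_x$.
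\end{proof}

\begin{lemma}\label{lem:constant}
Suppose that $X$ is projective, and let $Z$ be a connected component of the zero locus of $\omega$ in $X_{\Kb}$. Then $v(x)$ is independent of $x \in Z(\Kb)$.
\end{lemma}

\begin{proof}
Any two points of $Z$ are joined by a chain of projective curves. After enlarging $K$, it suffices to treat two rational points of a smooth, projective, geometrically connected curve $D$ mapping to $Z$. The pullback of $\omega$ to $D$ is zero. By \eqref{eq:HT}, the composite $\pi_1(D_C) \to T \to C(1)$ vanishes. Hence $P/\ker z$ is geometrically trivial on $D$, so it is pulled back from $K$. Its fibers at the two points are thus isomorphic as torsors with Galois action, and these determine the values.
\end{proof}

We write $v(Z)$ for this coset. The finitely many cosets $v(Z)$ are the \emph{critical values} of $(X,P,z)$.

\subsection{Varying the period}

Put $T_0 = \bigcap_z \ker z$, the intersection being over all periods.

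\begin{lemma}\label{lem:generic}
There is a non-empty subset $\Omega \subset \Per(\Kb)$, open for the $p$-adic topology, such that $\ker z = T_0$ for all $z \in \Omega$.
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_h$ be a basis of $\Per$. Each $z_i(T)$ spans a finite-dimensional normed $\bb{Q}_p$-vector space. So the set $N_i$ of non-zero norms of its elements lies in finitely many cosets of $|p|^{\bb{Z}}$ in $|p|^{\bb{Q}}$. Choose $\rho_i \in |p|^{\bb{Q}}$ such that the sets $\rho_iN_i$ are pairwise disjoint, and let $\Omega = \{\sum \lambda_iz_i : |\lambda_i| = \rho_i\}$. For $z \in \Omega$ and $t \in T$ we have $|z(t)| = \max_i \rho_i|z_i(t)|$.
\end{proof}

The next proposition converts equalities of values into equalities of forms.

\begin{proposition}\label{prop:differentiate}
Let $U \subset \Per$ be a dense Zariski open subset, $W \to U$ a finite \'etale map and $\Delta$ a $T$-torsor on $W$. Suppose that over every $z \in U(\Kb)$ there is a point $w \in W(\Kb)$ with $0 \in z_w(\Delta_w)$. Then $W_{\Kb}$ has a connected component on which $\omega_\Delta(z') = 0$ for all periods $z'$.
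\end{proposition}

\begin{proof}
Suppose not. After enlarging $K$, choose for each geometric component a period $z'$ with $\omega_\Delta(z') \neq 0$ on it. These forms together define a $1$-form $\eta$ on $W$. Shrinking $U$, we may assume that $\eta$ has no zeros.

The set $\Omega$ is Zariski dense, so we may choose $z_0 \in \Omega \cap U(\Kb)$. Choose a tangent vector $z_1$ at $z_0$ such that $\eta$ is non-zero on each of its finitely many lifts to $W$. Enlarge $K$ again and scale $z_1$, so that the disc $D = \{z_0+uz_1 : |u| \le 1\}$ has the following properties. It lies in $U$, and its $\Kb$-points lie in $\Omega$. The cover $W$ is a disjoint union of copies of $D$ over it. On each copy, $\eta = \phi(u)\,du$ with $|\phi|$ a non-zero constant.

Let $\zeta$ be a root of unity of order $p^k$, and put $z = z_0+\zeta z_1$. By assumption there are $w$ over $z$ and $\tilde{w} \in \Delta_w$ with $z_w(\tilde{w}) = 0$. For $\sigma$ in an open subgroup of $G_K$ we then have $z_w(\sigma\tilde{w}) = 0$, so that $\sigma\tilde{w}-\tilde{w} \in \ker z = T_0$. Hence $z'_w(\tilde{w}) \in C(1)$ is fixed by an open subgroup for every period $z'$, and it vanishes by Tate's theorem.

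Take for $z'$ the period chosen on the component of $w$. Apply Lemma~\ref{lem:F}(2) to the circle $|u| = 1$ in the copy of $D$ through $w$. It gives
\[
  0 = F(\tilde{w},\tilde{\zeta}) + \zeta\phi(\zeta)\tilde{\zeta}, \qquad |\tilde{\zeta}| = |p|^{-k}.
\]
There are finitely many copies of $D$, and $F$ is bounded on each circle. This is a contradiction for large $k$.
\end{proof}

\section{Stationary phase}

Let $\Lambda = \bb{Z}_p[[T]]$. For a $T$-torsor $P$ on $X$, let $\Lambda_P$ be the sheaf of functions $\phi \colon P \to \Lambda$ with $\phi(\tilde{x}+t) = [t]\phi(\tilde{x})$. For projective $X$ we put
\[
  \sh{A}(X,P) = R\Gamma(X_C,\Lambda_P).
\]
By finiteness of \'etale cohomology this is a perfect complex of $\Lambda$-modules, and its formation commutes with derived base change to quotients of $\Lambda$. The group $G_K$ acts on it semilinearly. In this section we read off critical values from this action.

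\subsection{Exponential characters}

Until the end of \S\ref{sec:decomposition} we fix a smooth $X$, a $T$-torsor $P$, a $K$-rational period $z$, and an integer $n$ with $|z(t)| \le |p|^n$ for all $t \in T$. We write $\omega = \omega_P(z)$.

Let $s$ be a variable on which $G_K$ acts by the cyclotomic character, so that $c \mapsto sc$ is an equivariant map $C(1) \to C[s]$. Put
\[
  R^+ = \sh{O}_C\langle p^{n-2}s\rangle, \qquad R = R^+[1/p], \qquad L = \operatorname{Frac}R \subset C((s)).
\]
If $|c| \le |p|^n$, then $e^{sc} \in 1+p^2R^+$. So $[t] \mapsto e^{sz(t)}$ defines an equivariant map $\Lambda \to R^+$. For any $c \in C(1)$ we put
\[
  E_c = R\cdot e^{-sc} \subset C[[s]].
\]
This free $R$-module of rank one is stable under the open subgroup of those $\sigma \in G_K$ with $|\sigma c-c| \le |p|^n$.

\begin{lemma}\label{lem:Ec}
If there is an $L$-linear isomorphism $L \otimes_R E_c \cong L \otimes_R E_{c'}$ which is equivariant for an open subgroup of $G_K$, then $|c-c'| \le |p|^{n-2}$.
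\end{lemma}

\begin{proof}
Suppose that $e^{-sc}$ maps to $\phi e^{-sc'}$ with $\phi \in L^\times$. Then $\phi e^{s(c-c')} \in C((s))$ is invariant under an open subgroup, so it is constant by Tate's theorem. Hence $e^{s(c'-c)} \in L$. Its logarithmic derivative is constant, so it has neither zeros nor poles on the disc. It is therefore a unit of $R$ with constant term $1$, and such a unit lies in $R^+$. Its linear coefficient gives the bound.
\end{proof}

Let $\sh{V}^+$ be the sheaf on $X_{C,\proet}$ whose sections are the sections $\phi$ of $\Oh^+ \hot_{\sh{O}_C} R^+$ over $P$ with $\phi(\tilde{x}+t) = e^{sz(t)}\phi(\tilde{x})$. Put $\sh{V} = \sh{V}^+[1/p,1/s]$.

\begin{lemma}\label{lem:primitive}
For projective $X$ there is a natural, hence equivariant, isomorphism
\[
  \sh{A}(X,P) \otimes^{\bb{L}}_\Lambda R[1/s] \cong R\Gamma(X_C,\sh{V}).
\]
\end{lemma}

\begin{proof}
The map $\Lambda_P \to \sh{V}^+$ induces $\sh{A}(X,P) \otimes^{\bb{L}}_\Lambda R^+ \to R\Gamma(X_C,\sh{V}^+)$. The character $e^{sz}$ is trivial modulo $p$. So the reduction of this map modulo $p$ is a direct sum of copies of
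\[
  R\Gamma(X_C,\bb{F}_p) \otimes \sh{O}_C/p \to R\Gamma(X_C,\sh{O}^+/p),
\]
which is an almost isomorphism by the primitive comparison theorem \cite[Thm.~5.1]{Sch}. The source of our map is derived $p$-complete, and so is the target in the almost sense, as one sees on affinoid perfectoids. Thus the map is an almost isomorphism. Now invert $p$ and $s$, which commutes with cohomology because $X_C$ is quasi-compact and separated.
\end{proof}

\subsection{The local computation}\label{sec:local}

Let $\sh{H}^j$ be the $j$-th cohomology sheaf of the Higgs complex $(\Omega^\bullet_X,\omega\wedge)$. It is coherent and supported on the zero locus of $\omega$. For a $K$-Banach space $M$ we abbreviate $(M \hot_K R)[1/s]$ to $M \hot R[1/s]$, and similarly for $E_c$. This construction is exact in $M$, since $R$ has an orthonormal basis over $K$ for an equivalent norm.

\begin{proposition}\label{prop:local}
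Let $V$ be a chart. Suppose that $F_0 \in \sh{O}(V_C)(1)$ satisfies $|F-F_0| \le |p|^n$ on $P \times_X V_\infty$. Then there are isomorphisms of $\sh{O}(V) \hot R[1/s]$-modules
\[
  \HH^j(V_C,\sh{V}) \cong \sh{H}^j(V) \hot R[1/s],
\]
compatible with restriction to rational subsets of $V$. If $F_0$ is a constant $c$, they give $G_K$-equivariant isomorphisms $\HH^j(V_C,\sh{V}) \cong \sh{H}^j(V) \hot E_c[1/s]$.
\end{proposition}

\begin{proof}
By \eqref{eq:F}, the hypothesis implies $|\omega_i| \le |p|^n$ on $V$. The section $\bb{e} = \exp(s(F-F_0))$ is a basis of $\sh{V}^+$ over $V_\infty$, and $\gamma\bb{e} = e^{-s\langle\gamma,\omega\rangle}\bb{e}$ for $\gamma \in \Gamma$. By acyclicity on affinoid perfectoids \cite[Lemma~4.10]{Sch}, the cohomology of $\sh{V}^+[1/p]$ on $V_C$ is the continuous cohomology of $\Gamma$ acting on the sections over $V_\infty$. By \cite[Lemma~4.5]{Sch}, these sections form the Banach space
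\[
  \widehat{\bigoplus}_{\alpha}\, \big(\sh{O}(V) \hot_K R\big)\, u^\alpha\bb{e}, \qquad \alpha \in (\bb{Z}[1/p] \cap [0,1))^d.
\]
Let $\tau_1,\dots,\tau_d$ be the standard generators of $\Gamma$. If $\alpha_i \neq 0$, then $\tau_i-1$ acts on the summand of index $\alpha$ as $\zeta e^{-s\omega_i}-1$, for a $p$-power root of unity $\zeta \neq 1$. Since $|\zeta-1| \ge |p|$ and $|e^{-s\omega_i}-1| \le |p|^2$, this operator has an inverse of norm at most $|p|^{-1}$. Hence only the summand $N$ of index $\alpha = 0$ contributes to the cohomology.

On $N$, the action of $\bb{Z}_p[[\Gamma]]$ extends to the Tate algebra $D = \bb{Q}_p\langle p^{-2}\log\tau_1,\dots,p^{-2}\log\tau_d\rangle$, which does not depend on the choice of generators. In $D$ the elements $\tau_i-1$ and $\log\tau_i$ differ by units and form regular sequences. Therefore $\HH^*(\Gamma,N) = \mathrm{Ext}^*_D(\bb{Q}_p,N)$, and this is computed by the Koszul complex $N \otimes \bigwedge^\bullet\Gamma^\vee$ of the operators $\log\gamma = -s\langle\gamma,\omega\rangle$. The identification is compatible with automorphisms of the pair $(\Gamma,N)$.

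The Koszul complex has terms $(\Omega^j(V) \hot_K R)(-j)\,\bb{e}$ and differential $-s\omega\wedge$. Invert $s$ and divide the term of degree $j$ by $(-s)^j$. This removes the twists and gives $(\Omega^\bullet(V),\omega\wedge) \hot R[1/s]\,\bb{e}$. A complex of finite $\sh{O}(V)$-modules has closed images, so its cohomology commutes with $\hot$. This proves the first claim.

If $F_0 = c$, then $\sigma\bb{e} = e^{s(c-\sigma c)}\bb{e}$ for $\sigma \in G_K$, because $F$ is invariant. This is the action on the generator $e^{-sc}$ of $E_c$.
\end{proof}

We now produce functions $F_0$. For a chart $V$, put
\[
  V_m = (P/p^mT) \times_X V[u_1^{1/p^m},\dots,u_d^{1/p^m}].
\]
The affinoid perfectoid $P \times_X V_\infty$ is the limit of the $V_{m,K'}$, for finite extensions $K'/K$, and functions from these finite levels are dense in its ring of functions. So we can find $m$, $K'$ and
\begin{equation}\label{eq:approx}
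  F_0 \in \sh{O}(V_{m,K'})(1) \quad \text{with } |F-F_0| \le |p|^n \text{ on } P \times_X V_\infty.
\end{equation}

\begin{lemma}\label{lem:vanishing}
If $\omega$ has no zero on the chart $V$, then $R\Gamma(V_C,\sh{V}) = 0$.
\end{lemma}

\begin{proof}
Take $F_0$ as in \eqref{eq:approx}. The space $V_m$ is a chart with coordinates $u_i^{1/p^m}$. By uniqueness in Lemma~\ref{lem:F}, its function $F$ is pulled back from that of $V$. The space $P \times_X (V_m)_\infty$ is covered by the translates of the diagonal copy of $P \times_X V_\infty$, where $T$ acts on the first factor only. Translation by $t$ fixes $F_0$ and changes $F$ by $z(t)$, so $|F-F_0| \le |p|^n$ holds everywhere. Proposition~\ref{prop:local} now gives $R\Gamma(V_{m,C},\sh{V}) = 0$. Since $V_{m,C} \to V_C$ is a torsor under a finite group, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:near}
Let $Z$ be a closed subvariety of the zero locus of $\omega$, and suppose that $c \in v(x)$ for all $x \in Z(\Kb)$. Then every point of the adic space $Z$ has an open neighbourhood in $X$ which is a chart with $|F-c| \le |p|^n$.
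\end{lemma}

\begin{proof}
Start with any open chart $V$ around the point and take $F_0$ as in \eqref{eq:approx}. By Lemma~\ref{lem:F}(1), $F$ takes values in $c+z(T)$ over the points of $(Z \cap V)(\Kb)$. So $|F_0-c| \le |p|^n$ at all $\Kb$-points of $V_{m,K'}$ over $Z$. We may replace $c$ in this inequality by a nearby algebraic element, and enlarge $K'$ to contain it. By the maximum principle, the open subset $\{|F_0-c| \le |p|^n\}$ then contains the whole preimage of $Z$. The finite map $V_{m,K'} \to V$ is closed, so this subset contains the preimage of an open neighbourhood of $Z \cap V$. Any rational subset of $V$ inside this neighbourhood will do.
\end{proof}

\subsection{The decomposition}\label{sec:decomposition}

Now let $X$ be smooth and projective, not necessarily connected. Enlarge $K$ so that the connected components $Z$ of the zero locus of $\omega$ are geometrically connected. Each $v(Z)$ is then stable under $G_K$, and so is $E_c$ for $c \in v(Z)$.

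\begin{definition}
We call $Z$ \emph{simple of index $r$} if, after enlarging $K$, there are a Zariski open neighbourhood $U$ of $Z$, a smooth morphism $h \colon U \to U'$ to a smooth variety of dimension $r$, and a $T$-torsor $P'$ on $U'$, such that $P|_U \cong h^*P'$ and $h(Z)$ is an isolated zero of $\omega_{P'}(z)$.
\end{definition}

\begin{theorem}[Stationary phase]\label{thm:phase}
There is a natural $G_K$-equivariant decomposition
\[
  \HH^i\big(\sh{A}(X,P) \otimes^{\bb{L}}_\Lambda L\big) = \bigoplus_Z M^i_Z
\]
with the following properties.
\begin{enumerate}
\item For $c \in v(Z)$, the semilinear representation $M^i_Z$ is a successive extension of copies of $L \otimes_R E_c$.
\item If $Z$ is simple of index $r$, then $M^r_Z \neq 0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mu$ be the projection from $X_{C,\proet}$ to the topological space of the adic space $X$ over $K$. By Lemma~\ref{lem:vanishing}, $R\mu_*\sh{V}$ is supported on the disjoint closed subsets $Z$, so it is the direct sum of its restrictions to them. With Lemma~\ref{lem:primitive}, this gives the decomposition. Moreover
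\begin{equation}\label{eq:excision}
  M^i_Z = \HH^i(U_C,\sh{V}) \otimes_{R[1/s]} L
\end{equation}
for every open neighbourhood $U$ of $Z$ which meets no other component.

(1) Let $\sh{R}^j$ be the summand of $R^j\mu_*\sh{V}$ supported on $Z$. By Lemma~\ref{lem:near} and Proposition~\ref{prop:local}, it is equivariantly isomorphic to $\sh{H}^j \hot E_c[1/s]$ near each point of $Z$. For any $K$-Banach space $M$ we have $(M \hot R[1/s])^{G_K} = M$, by expanding in powers of $s$ and applying Tate's theorem. Hence
\[
  \sh{F}^j = (\sh{R}^j \otimes_R E_{-c})^{G_K}
\]
is isomorphic to $\sh{H}^j$ near each point of $Z$ and is zero elsewhere, so it is a coherent sheaf on $X$. The natural map $\sh{F}^j \otimes_{\sh{O}_X} (\sh{O}_X \hot E_c[1/s]) \to \sh{R}^j$ is an isomorphism, as one checks locally.

Compute cohomology with a finite affinoid cover. Tate's acyclicity theorem, the finiteness of coherent cohomology and the exactness of $\hot$ give
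\[
  \HH^k(X,\sh{R}^j) = \HH^k(X,\sh{F}^j) \otimes_K E_c[1/s].
\]
After tensoring with $L$, the Leray spectral sequence thus converges to $M^*_Z$ and starts with finite direct sums of copies of $L \otimes E_c$. This object is simple, since it has dimension one, and (1) follows.

(2) Enlarge $K$ so that the data in the definition are defined over $K$ and $Z$ has a rational point. Shrink $U$ so that it meets no other component, and put $y = h(Z)$. Let $V \subset U'$ be a chart around $y$ as in Lemma~\ref{lem:near}. Take it so small that it contains no other zero of $\omega' = \omega_{P'}(z)$, and that the smooth map $h$ has an analytic section over it.

Let $\sh{V}'$ be the sheaf attached to $P'$. The sheaf $\Omega^r/(\omega' \wedge \Omega^{r-1})$ on $V$ is non-zero and supported at $y$. By Proposition~\ref{prop:local}, $\HH^r(V_C,\sh{V}')$ is therefore a non-zero free $R[1/s]$-module. The section shows that it is a direct summand of $\HH^r(h^{-1}(V)_C,\sh{V})$. Now apply \eqref{eq:excision}.
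\end{proof}

\subsection{Comparing two varieties}

Theorem~\ref{thm:phase} and Lemma~\ref{lem:Ec} determine critical values up to an error. We remove the error by going up the tower of covers.

\begin{theorem}\label{thm:compare}
Let $X$ and $Y$ be smooth projective varieties over $K$ with $T$-torsors $P$ and $Q$. Suppose that there is a $\Lambda$-linear, $G_K$-equivariant map
\[
  \Phi \colon \HH^r(Y_C,\Lambda_Q) \to \HH^r(X_C,\Lambda_P)
\]
whose kernel is a torsion $\Lambda$-module. Let $z$ be a period and let $Z$ be a component of the zero locus of $\omega_Q(z)$ which is simple of index $r$. Then $v(Z)$ is a critical value of $(X,P,z)$.
\end{theorem}

\begin{proof}
Scale $z$ so that $|z(t)| \le 1$ on $T$. Let $\sh{U} \subset \Spec\Lambda[1/p]$ be a dense open subset on which $\Phi$ is injective, and on which its cokernel and all cohomology modules of $\sh{A}(X,P)$ and $\sh{A}(Y,Q)$ are locally free. Characters of finite order are Zariski dense in $\Spec\Lambda[1/p]$, so $\sh{U}$ contains one, say $\psi$.

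Let $n \geq 0$ be such that $\psi$ is trivial on $p^nT$. Form the rings $R$ and $L$ for this $n$. The character $e^{sz}$ defines a map from $\Lambda_n = \bb{Z}_p[[p^nT]]$ to $R$, and
\[
  S = \Lambda \otimes_{\Lambda_n} R
\]
is a finite \'etale $R$-algebra. The pair $(\psi, s = 0)$ is a $C$-point of $\Spec S$. Let $L'$ be the function field of the component through this point. It is a direct factor of $S \otimes_R L$, and it is stable under $G_K$ after enlarging $K$. Since $\Spec L'$ maps into $\sh{U}$, the map $\Phi$ induces an equivariant injection
\begin{equation}\label{eq:injection}
  \HH^r\big(\sh{A}(Y,Q) \otimes^{\bb{L}}_\Lambda L'\big) \hookrightarrow \HH^r\big(\sh{A}(X,P) \otimes^{\bb{L}}_\Lambda L'\big).
\end{equation}
We regard both sides as finite-dimensional semilinear representations over $L$, and compare their Jordan--H\"older factors.

Put $X_n = P/p^nT$, so that $P \to X_n$ is a $p^nT$-torsor. By Shapiro's lemma,
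\[
  \sh{A}(X,P) \otimes^{\bb{L}}_\Lambda (S \otimes_R L) = \sh{A}(X_n,P) \otimes^{\bb{L}}_{\Lambda_n} L,
\]
where $t \in T$ acts on the right through translation on $P$. The form on $X_n$ is the pullback of $\omega_P(z)$, and each critical value on $X_n$ is contained in a critical value on $X$. Enlarge $K$ and apply Theorem~\ref{thm:phase} to $X_n$. It shows that every factor of the target of \eqref{eq:injection} is of the form $L \otimes E_{c'}$, with $c'$ in a critical value of $(X,P,z)$.

Do the same with $Y_n = Q/p^nT$. The torsor $Q|_Z$ is pulled back from a point. Hence $T/p^nT$ permutes the geometric components $Z'$ of the preimage of $Z$ simply transitively. Each $Z'$ is simple of index $r$. By Theorem~\ref{thm:phase}(2), the sum $\bigoplus_{Z'} M^r_{Z'}$ is a non-zero free $(S \otimes_R L)$-module. Its $L'$-part is therefore a non-zero subrepresentation of the source of \eqref{eq:injection}, and all its factors are of the form $L \otimes E_c$ with $c \in v(Z)$.

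It follows that $L \otimes E_c \cong L \otimes E_{c'}$ for some such $c$ and $c'$. By Lemma~\ref{lem:Ec}, $|c-c'| \le |p|^{n-2}$. This holds for all large $n$. The set $v(Z)$ and the union of the critical values of $(X,P,z)$ are compact, so they meet. Finally, two cosets of $z(T)$ which meet are equal.
\end{proof}

\section{The Hom-theorem}

In this section $X$ and $Y$ are smooth, projective and geometrically connected. We first check that a dominant homotopy map satisfies the hypothesis of Theorem~\ref{thm:compare}, and then construct the morphism.

\subsection{Homotopy maps}

We follow the conventions of \cite[\S2]{SS}. Requiring base points is harmless, since every unpointed map over $(\Spec K)_\et$ lifts to a pointed one \cite[Prop.~2.4]{SS}.

A homotopy map $f$ induces a homomorphism $\pi_1(X) \to \pi_1(Y)$ over $G_K$, and hence a pullback of torsors and local systems. It also induces maps $\HH^i(Y,\sh{L}) \to \HH^i(X,f^*\sh{L})$ for finite local systems $\sh{L}$, natural in $\sh{L}$ and compatible with cup products. Tensor $\sh{L}$ with the functions on $\mathrm{Gal}(K'/K)$ and pass to the colimit over $K'$. This gives $G_K$-equivariant maps
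\[
  f^* \colon \HH^i(Y_C,\sh{L}) \to \HH^i(X_C,f^*\sh{L})
\]
with the same properties, which extend to inverse limits of finite local systems. For $\sh{L} = \Lambda_Q$ they are $\Lambda$-linear, by compatibility with the cup product by $\HH^0(Y_C,\Lambda) = \Lambda$. Through \eqref{eq:HT} they define a map of graded algebras $f^*$ on global forms, and
\begin{equation}\label{eq:pullback}
  \omega_{f^*Q}(z) = f^*\omega_Q(z).
\end{equation}
These data are all that we use of $f$, and they persist when $K$ is enlarged.

\begin{lemma}\label{lem:injective}
Let $f$ be dominant. Then $f^*$ is injective on $\HH^i(Y_C,\sh{L})[1/p]$ for every $\bb{Z}_p$-local system $\sh{L}$ on $Y$. For every $T$-torsor $Q$ on $Y$, the kernel of $f^*$ on $\HH^i(Y_C,\Lambda_Q)$ is a torsion $\Lambda$-module.
\end{lemma}

\begin{proof}
Let $\alpha \in \HH^i(Y_C,\sh{L})[1/p]$ be non-zero. By Poincar\'e duality there is a class $\beta$ with dual coefficients such that $\alpha \cup \beta$ generates $\HH^{2\dim Y}(Y_C,\bb{Q}_p)$. Then $f^*\alpha \cup f^*\beta \neq 0$, which proves the first claim.

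For the second, choose a character $\psi$ of some $T/p^nT$ at which all cohomology modules of $\sh{A}(Y,Q)$ and $\sh{A}(X,f^*Q)$ are locally free. The fiber of $f^*$ at $\psi$ is a direct summand of $f^*$ with coefficients in $\bb{Q}_p[T/p^nT]$, so it is injective by the first claim. A map of vector bundles on an integral scheme which is injective on one fiber is generically injective.
\end{proof}

\subsection{From correspondences to morphisms}

\begin{proposition}\label{prop:morphism}
Over an algebraically closed field of characteristic $0$, let $X$ be smooth, projective and connected. Let $\Yb$ be an irreducible closed subvariety of dimension $r$ of an abelian variety $B$, with trivial stabilizer. Let $\lambda \colon \HH^0(B,\Omega^1_B) \to \HH^0(X,\Omega^1_X)$ be a linear map satisfying the following conditions.
\begin{enumerate}
\item[(i)] Any $r+1$ forms in the image of $\lambda$ have wedge product zero.
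\item[(ii)] There are a smooth irreducible variety $W$, a morphism $\alpha \colon W \to X$ and a dominant morphism $\beta \colon W \to \Yb$ with $\alpha^*\lambda(\omega) = \beta^*\omega$ for all $\omega$.
\end{enumerate}
Then there is a unique morphism $g \colon X \to \Yb$ with $g^* = \lambda$, and it is surjective.
\end{proposition}

\begin{proof}
By (i) and (ii), the forms $\lambda(\omega)$ span a subspace of dimension exactly $r$ of the cotangent space on a dense open subset $X^\circ \subset X$. Hence any $g$ with $g^* = \lambda$ is surjective. Two such morphisms have the same differential as maps to $B$, so they differ by a translation. This translation preserves $\Yb$ and is thus zero. This proves uniqueness.

All the data descend to a countable algebraically closed field $k$, which we embed in $\bb{C}$. By uniqueness, a solution over $\bb{C}$ is invariant under $\mathrm{Aut}(\bb{C}/k)$ and descends to $k$. So we may work over $\bb{C}$.

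By Lemma~\ref{lem:gauss}, there is a smooth dense open subset $\Yb^\circ \subset \Yb$ on which the Gauss map to the Grassmannian $\mathrm{Gr}$ of $r$-planes in $\Lie B$ is quasi-finite. Choose $w \in W$ with $y = \beta(w) \in \Yb^\circ$ at which $\beta$ is a submersion, and put $x = \alpha(w)$. Then $x \in X^\circ$ by (ii).

The forms $\lambda(\omega)$ are closed. Integrating them gives a holomorphic germ $\phi \colon (X,x) \to (B,y)$ with $\phi^*\omega = \lambda(\omega)$, and $\phi \circ \alpha = \beta$ near $w$. As $\phi$ has constant rank $r$, its image is the germ of an $r$-dimensional submanifold. This germ contains the germ of $\Yb$ at $y$, so the two are equal. Thus $\phi$ maps into $\Yb^\circ$.

The image of $d\phi$ is given by an algebraic map $X^\circ \to \mathrm{Gr}$ defined by $\lambda$. So the graph of $\phi$ lies in the algebraic variety $X^\circ \times_{\mathrm{Gr}} \Yb^\circ$, which has dimension at most $\dim X$. The Zariski closure $\Sigma \subset X \times \Yb$ of this graph is therefore irreducible and generically finite over $X$. The pullbacks of $\lambda(\omega)$ and $\omega$ agree on the smooth locus of $\Sigma$, since they agree on an analytic open subset of it.

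Over a small ball in $X^\circ$ above which $\Sigma$ is \'etale, consider two branches $\phi_1,\phi_2$ of $\Sigma$, viewed as maps to $\Yb$. They have the same differential, so $\phi_2 = \phi_1+b$ for a constant $b \in B$. Both have rank $r$, so their images are Zariski dense in $\Yb$. Hence $\Yb+b = \Yb$ and $b = 0$. It follows that $\Sigma$ is the graph of a rational map. A rational map from a smooth variety to an abelian variety is a morphism, and this is the required $g$.
\end{proof}

\subsection{Finishing the proof}\label{sec:finish}

\begin{theorem}\label{thm:main}
Let $f \colon X_\et \to Y_\et$ be a dominant homotopy map, and let $a \colon Y \to B$ be a morphism to a torsor under an abelian variety whose image $\Yb$ has trivial stabilizer. Then there is a unique $K$-morphism $g \colon X \to \Yb$ with $g^* = f^*a^*$ on $\HH^0(B,\Omega^1_B)$, and it is surjective.
\end{theorem}

\begin{proof}
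Put $r = \dim\Yb$ and $\lambda = f^*a^*$. We verify the conditions of Proposition~\ref{prop:morphism} over $\Kb$. The resulting morphism is then defined over $K$, because it is unique and $\lambda$ is defined over $K$. In particular we may enlarge $K$, and assume that $B$ is an abelian variety.

Condition (i) holds because it holds for $a^*$, and $f^*$ is a map of algebras.

For (ii), let $T = T_pB$ and identify $\Per$ with $\HH^0(B,\Omega^1_B)$ as in Example~\ref{ex:kummer}. Put $Q = a^*Q_B$ and $P = f^*Q$. Then $\omega_P(z) = \lambda(z)$ by \eqref{eq:pullback}. Choose a smooth dense open subset $\Yb^\circ \subset \Yb$ over which $a$ is smooth, and let
\[
  \sh{N} = \{(y,z) \in \Yb^\circ \times \Per : z \text{ vanishes on the tangent space of } \Yb \text{ at } y\}
\]
be its conormal bundle. It is irreducible, it has the same dimension as $\Per$, and it dominates $\Per$ by Lemma~\ref{lem:gauss}. So there is a dense open subset $U \subset \Per$ over which $\sh{N}_U \to U$ is finite, \'etale and surjective.

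Let $(y,z) \in \sh{N}_U(\Kb)$. Then $y$ is an isolated zero of $z$ on $\Yb^\circ$. Hence each connected component of $a^{-1}(y)$ is a component of the zero locus of $\omega_Q(z)$ which is simple of index $r$. Its critical value is $z_y(Q_{B,y})$. By Lemma~\ref{lem:injective} and Theorem~\ref{thm:compare}, the zero locus of $\lambda(z)$ has a connected component all of whose $\Kb$-points $x$ satisfy
\begin{equation}\label{eq:match}
  z_x(P_x) = z_y(Q_{B,y}).
\end{equation}

Let $\sh{Z} \subset X \times U$ be the closed subset of pairs $(x,z)$ such that $\lambda(z)$ vanishes at $x$. We have just seen that it surjects onto $U$. Choose a closed point on each connected component of its generic fiber, and let $\sh{Z}'$ be the closure of these points. After shrinking $U$, the map $\sh{Z}' \to U$ is finite \'etale, and $\sh{Z}'$ surjects onto the Stein factorization of $\sh{Z} \to U$. So $\sh{Z}'$ meets every connected component of every geometric fiber of $\sh{Z}$.

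Put $W = \sh{Z}' \times_U \sh{N}_U$, with its projections $\alpha$ to $X$ and $\beta$ to $\Yb$. Let $\Delta = \alpha^*P-\beta^*Q_B$. At a point $w = (x,y,z)$ we have
\[
  z_w(\Delta_w) = z_x(P_x)-z_y(Q_{B,y}).
\]
By \eqref{eq:match}, over every $z \in U(\Kb)$ there is a point $w$ at which this coset contains $0$. Proposition~\ref{prop:differentiate} now gives a component of $W_{\Kb}$ on which $\alpha^*\lambda(\omega) = \beta^*\omega$ for all $\omega$. This component is finite \'etale over $\sh{N}_U$, so it dominates $\Yb$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:cor}]
The given embedding of $Y$ factors through the map $a$ from $Y$ to its Albanese torsor, so $a$ is a closed embedding. A translation which preserves $a(Y)$ induces a translation of the given abelian variety which preserves $Y$. The latter is zero, so the former fixes $a(Y)$ pointwise and is zero too. Thus Theorem~\ref{thm:main} applies to $a$ and gives $f^{\mathrm{alg}}$. A composite of dominant homotopy maps is dominant by Lemma~\ref{lem:injective}, and the remaining claims in (1) follow from uniqueness.

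For (2), put $T = T_p\Alb(Y)$. The two maps $T_p\Alb(X) \to T$ have the same composite with every period, by \eqref{eq:HT} and (1). So their difference takes values in $T_0$. By the Hodge--Tate decomposition of $T$, the representation $T_0 \otimes C$ is contained in a direct sum of copies of $C$, and is therefore such a sum itself. By Sen's theorem \cite{Sen}, inertia acts on $T_0$ through a finite quotient. Hence $T_0 = 0$.
\end{proof}

\appendix

\section{Gauss maps}\label{app}

We include a short proof of the following result of Weissauer \cite[Thms.~1 and 2]{We}. Its second assertion is classical.

\begin{applemma}\label{lem:gauss}
Let $\Yb$ be an irreducible closed subvariety with finite stabilizer of an abelian variety $B$, over an algebraically closed field of characteristic $0$. Let $\sh{N}$ be the conormal bundle of its smooth locus. Then the projection $q \colon \sh{N} \to \HH^0(B,\Omega^1_B)$ is dominant, and the Gauss map $y \mapsto T_y\Yb \subset \Lie B$ is generically finite.
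\end{applemma}

\begin{proof}
We may work over $\bb{C}$. Both the source and the target of $q$ have dimension $\dim B$. Suppose that the image of $q$ has codimension $k > 0$. Over a general point $\omega$ of the image, the fiber is smooth of dimension $k$, and $dq$ surjects onto the tangent space $H_\omega$ of the image.

The tautological $1$-form $\langle\omega,dy\rangle$ vanishes on $\sh{N}$, and so does its differential. Hence $H_\omega$ annihilates the tangent spaces of the fiber, viewed inside $\Lie B$. For dimension reasons these tangent spaces all equal $H_\omega^\perp$. Since they are constant, the closure of each component of the fiber is a translate of an abelian subvariety of dimension $k$.

Such translates cover a dense open subset of $\Yb$. There are only countably many abelian subvarieties $B' \subset B$, and each set $\{y : y+B' \subset \Yb\}$ is closed. So one of these sets, with $\dim B' = k$, is all of $\Yb$. This contradicts the finiteness of the stabilizer. Thus $q$ is dominant, and hence generically finite.

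A form which is conormal at $y$ is conormal along the whole fiber of the Gauss map through $y$. So the general fiber of the Gauss map is finite as well.
\end{proof}

\end{document}
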